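\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\sF}{\mathsf{F}}

\begin{document}

\title[The $n!$ theorem without a cyclic vector]{The $n!$ theorem without a cyclic vector: the isospectral commuting variety is Gorenstein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Haiman's conjecture that the isospectral commuting variety of $\mathfrak{gl}_n$ is Gorenstein, and show that it is normal. The $n!$ theorem is the restriction of this statement to pairs of matrices with a cyclic vector. We deduce that the scheme of commuting matrices is reduced, normal and Cohen--Macaulay.
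\end{abstract}

\maketitle

\section{Introduction}

\subsection{The $n!$ theorem and commuting matrices}
Fix $n\geq 1$, and put $G=\mathrm{GL}_n(\CC)$, $\fg=\mathfrak{gl}_n(\CC)$ and $R_n=\CC[x_1,y_1,\dots,x_n,y_n]$. The \emph{commuting scheme} $C_n\subseteq\fg^2$ is defined by the entries of the matrix equation $[A,B]=0$. The \emph{isospectral commuting variety} is the reduced closed subscheme
$$\IC_n\subseteq\fg^2\times\CC^{2n}$$
whose points consist of a commuting pair $(A,B)$ and an ordering $(x_1,y_1),\dots,(x_n,y_n)$ of its joint eigenvalues, counted with multiplicity. The symmetric group $S_n$ acts by changing the ordering.

For a partition $\lambda$ of $n$, the Garsia--Haiman module $\mathrm{GH}_\lambda$ is the quotient of $R_n$ by the ideal of those $p$ for which $p(\partial)$ kills $\det(x_i^ay_i^b)_{1\leq i\leq n,\,(a,b)\in\lambda}$. Haiman's $n!$ theorem \cite{Hai2}, for which Griffeth \cite{Gri} has given a proof by quaternionic rotation of Cherednik algebras, says that $\dim\mathrm{GH}_\lambda=n!$.

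Haiman showed that this equality, for all $\lambda$, is equivalent to the Gorenstein property of the isospectral Hilbert scheme. Commuting pairs equipped with a cyclic vector form a principal $G$-bundle over the Hilbert scheme of $n$ points in the plane. So the $n!$ theorem says exactly that $\IC_n$ is Gorenstein \emph{over the pairs that have a cyclic vector}. The ring $\mathrm{GH}_\lambda$ is the coordinate ring of the fiber over the pair of multiplication operators on the span of the monomials in $\lambda$. Haiman conjectured that the cyclic vector is unnecessary (\cite[\S8]{Hai1} and \cite[\S5.2]{Hai2}). We prove this conjecture.

\begin{theorem}\label{main}
For every $n$, the variety $\IC_n$ is normal and Gorenstein, with trivial canonical sheaf.
\end{theorem}

\subsection{The commuting scheme and diagonal coinvariants}
Theorem \ref{main} determines the homology of the Koszul complex $\Lambda$ of the $n^2$ entries of $[A,B]$.

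\begin{theorem}\label{commuting}
For all $i\geq0$ there is an isomorphism
$$H_i(\Lambda)\cong\Big(\CC[\IC_n]\otimes\textstyle\bigwedge^i\CC^n\Big)^{S_n},$$
where $\CC^n$ is the permutation representation. In particular $C_n=\IC_n/S_n$ is reduced, normal and Cohen--Macaulay. The syzygies of the entries of $[A,B]$ are generated by the Koszul syzygies and the identities
$$\mathrm{tr}\big((\alpha A+\beta B)^d\,[A,B]\big)=0\qquad(\alpha,\beta\in\CC,\ 0\leq d\leq n-1).$$
\end{theorem}

The Garsia--Haiman modules and the diagonal coinvariant ring thus occur as fibers of one finite map with Gorenstein source.

\begin{corollary}\label{fibers}
The map $\IC_n\to C_n$ is flat of degree $n!$, with Gorenstein fibers, over the pairs whose joint centralizer has dimension $n$. Its fiber over $(0,0)$ is the spectrum of the diagonal coinvariant ring, of length $(n+1)^{n-1}$. The Cohen--Macaulay type of $C_n$ at the origin is the Catalan number $\frac1{n+1}\binom{2n}{n}$.
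\end{corollary}

\subsection{Earlier work}
The closest result is due to Ginzburg \cite{Gin}, who used Hodge modules to prove that the \emph{normalization} of $\IC_n$ is Gorenstein. He introduced the complex $\cR$ of Section \ref{complex} and identified it with the structure sheaf of the normalization. The new point in Theorem \ref{main} is that $\cR$ is generated by a single element, so that no normalization is needed. Our argument also reproves Ginzburg's description of $\cR$ for $\mathfrak{gl}_n$. Recent refinements of the $n!$ theorem such as \cite{GKSX} stay within the Hilbert scheme. Ercan \cite{Erc} has disproved the higher-dimensional conjectures that Haiman posed in the same section of \cite{Hai2}.

That $C_n$ is reduced and Cohen--Macaulay is an old conjecture, usually attributed to Artin and Hochster. See \cite{Hre} for computations in small rank and for conjectures on the syzygies. The $G$-invariant part of the coordinate ring is reduced by \cite{GaGi}, and the invariant part of the Koszul homology is computed in \cite{LNY}. A proof of normality and of the Cohen--Macaulay property by different methods is announced in the preprint \cite{Cha}, which we do not use.

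The Koszul complexes of Section \ref{adding} are relative versions of the dg flag Hilbert schemes of \cite{GNR}. We compose them as Schiffmann and Vasserot \cite{ScVa} compose Hall products. The splitting in Section \ref{splitting} is in the spirit of Kov\'acs's criterion for rational singularities \cite{Kov}.

\subsection{Note on the exposition}
The idea is to realize the zero pair of $n\times n$ matrices as the action of $x$ and $y$ on $\fm^{n-1}/\fm^n$, where $\fm=(x,y)\subseteq\CC[x,y]$. The worst point of $C_n$ can then be studied on the Hilbert scheme of $\binom{n+1}2$ points, where Haiman's theorems apply. Since we use those theorems, we do not obtain another proof of the $n!$ theorem. We work only in characteristic zero, and we do not find equations for $\IC_n$. Everything is trivial for $n=1$, so in the proofs of the three results above we assume $n\geq2$.

\subsection{Use of AI}
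The arguments and the text of this paper were produced by an AI system.

\section{Koszul complexes and Hilbert schemes}

\subsection{Conventions}
If $s$ is a section of a vector bundle $\mathcal V$ of rank $r$, then $K(s)=\bigwedge^\bullet\mathcal V^*$ is its Koszul complex, placed in degrees $-r,\dots,0$. Exterior multiplication gives
\begin{equation}\label{koszul dual}
K(s)^\vee\cong K(s)\otimes\det\mathcal V\,[-r].
\end{equation}
We write $\DD$ for Grothendieck duality, so that $\DD\OO=\omega[d]$ on a smooth variety of dimension $d$. Complexes on affine schemes are identified with complexes of modules. We write $\det$ for the sign representation.

Let $U\subseteq\CC^{2n}$ be the set of $n$-tuples of distinct points of the plane. Its complement has codimension two. Let $T\subseteq G$ be the diagonal torus.

\subsection{Commuting pairs}
A matrix is \emph{regular} if its minimal polynomial has degree $n$.

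\begin{lemma}\label{codim}
The variety $\IC_n$ is irreducible of dimension $n^2+n$, and it is nonsingular in codimension one.
\end{lemma}
\begin{proof}
The space $C_n$ is irreducible \cite{Ger}. The part of $\IC_n$ over $U$ is the image of $G/T\times U$, so it is irreducible of dimension $n^2+n$. Its closure is $S_n$-stable and maps onto $C_n$, because $\IC_n\to C_n$ is finite. The fibers of this map are $S_n$-orbits, so the closure is all of $\IC_n$.

Suppose that $A$ is regular. Then $B=h(A)$ for a unique polynomial $h$ of degree less than $n$, and $y_i=h(x_i)$. The corresponding open subset of $\IC_n$ is therefore
$$(\fg^{\mathrm{reg}}\times_{\CC^n/S_n}\CC^n)\times\{h\}.$$
It is smooth, since the characteristic polynomial is a smooth map on $\fg^{\mathrm{reg}}$. The same holds where $B$ is regular.

Now stratify $\fg$ by Jordan type. The commuting pairs for which $A$ lies in a given stratum with $e$ distinct eigenvalues form an irreducible set of dimension $n^2+e$. If $A$ is not regular then $e\leq n-1$. If $e=n-1$, then such an $A$ is semisimple and a general $B$ commuting with it is regular. Hence the pairs with neither matrix regular form a set of dimension at most $n^2+n-2$.
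\end{proof}

\subsection{Ginzburg's complex}\label{complex}
Let $\cG$ be the variety of triples $(F_\bullet,A,B)$, where $F_\bullet$ is a complete flag in $\CC^n$ and the matrices $A,B$ preserve it. They are not required to commute. Let $\fb$ and $\fn$ be the bundles of endomorphisms sending each $F_i$ into $F_i$ and into $F_{i-1}$, respectively. Then $\cG$ is the total space of $\fb\oplus\fb$ over the flag variety, so
\begin{equation}\label{canonical}
\dim\cG=\tbinom n2+n^2+n\quad\text{and}\quad\omega_\cG\cong\det\fn\otimes(\det\fb)^{-2}\cong(\det\fn)^{-1}\cong(\det\fb)^{-1}.
\end{equation}
Recording $A$, $B$ and their eigenvalues on the lines $F_i/F_{i-1}$ gives a projective morphism $q:\cG\to\fg^2\times\CC^{2n}$. The commutator $[A,B]$ is a section $s$ of $\fn$, and we put
$$\cR=Rq_*K(s).$$
Give degree one to the matrix entries and to the $x_i$ and $y_i$, and degree two to $\fn^*$. The cohomology modules of $\cR$ are then finitely generated and non-negatively graded. In degree zero there is only the line spanned by $1\in H^0(\cR)$.

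\begin{lemma}\label{self dual}
The complex $\cR$ is supported on $\IC_n$, and $\DD\cR\cong\cR[n^2+n]$. Over $U$ the section $s$ is transverse to the zero section, and its zero scheme is $G/T\times U$.
\end{lemma}
\begin{proof}
The zero set of $s$ maps into $\IC_n$. The duality follows from \eqref{koszul dual} and \eqref{canonical}, since $\DD$ commutes with $Rq_*$.

At a zero of $s$ over $U$ we may take $A$ and $B$ diagonal and $F_\bullet$ standard. On each root space $(\mathrm{ad}\,A,\mathrm{ad}\,B)$ acts by a non-zero pair of scalars $(x_i-x_j,y_i-y_j)$. So the derivative $(a,b)\mapsto[a,B]+[A,b]$ maps $\fn^2$ onto $\fn$. The zero scheme is thus smooth, and $G/T\times U$ maps bijectively onto it.
\end{proof}

\subsection{Hilbert schemes}
Let $H_m$ be the Hilbert scheme of ideals of colength $m$ in $\CC[x,y]$. The \emph{isospectral Hilbert scheme} $X_m\subseteq H_m\times\CC^{2m}$ is the reduced subscheme recording an ideal and an ordering of its support cycle. Let $P_m$ be the direct image of $\OO_{X_m}$ on $H_m$. It carries compatible actions of $R_m$ and $S_m$. The nested Hilbert scheme $H_{m,m+1}$ is smooth and irreducible of dimension $2m+2$ \cite{Che}. We use the following three facts.

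\begin{theorem}[Haiman; Bridgeland, King and Reid]\label{haiman}
\leavevmode
\begin{itemize}
\item[(a)] The sheaf $P_m$ is a vector bundle, and its fibers are regular representations of $S_m$.
\item[(b)] Put $X_{m,m+1}=H_{m,m+1}\times_{H_m}X_m$. The natural map $g:X_{m,m+1}\to X_{m+1}$ satisfies $Rg_*\OO=\OO$.
\item[(c)] For $J\in H_m$, let $M_J=P_m(J)\otimes\det$, where $P_m(J)$ is the fiber at $J$. Then $(P_m\otimes^L_{R_m}M_J)^{S_m}$ is isomorphic to the skyscraper sheaf $\OO_J$.
\end{itemize}
\end{theorem}

Parts (a) and (b) are proved in \cite[\S3]{Hai2}; see also \cite[\S3]{GKSX} for (b). The fiber product in (b) is reduced, being finite, flat and generically \'etale over a smooth variety. For (c), the functor $R\Gamma(P_m\otimes-)$ is an equivalence from $D^b(H_m)$ to the bounded derived category of finitely generated $S_m$-equivariant $R_m$-modules (\cite{BKR} and \cite{Hai3}). It sends $\OO_J$ to $P_m(J)$. Its inverse is its left adjoint $(P_m^*\otimes^L_{R_m}-)^{S_m}$, and $P_m^*\cong P_m\otimes\OO(-1)\otimes\det$ by \cite{Hai2}.

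\subsection{Adding points}\label{adding}
Let $N_c$ be the noncommutative Hilbert scheme. It parametrizes quadruples $(V,A,B,v)$ with $\dim V=c$, where the vector $v$ generates $V$ under the endomorphisms $A$ and $B$. Equivalently, it parametrizes left ideals of codimension $c$ in the free algebra on two generators. It is smooth, and $H_c$ is the closed subscheme on which $[A,B]=0$.

Let $N_{m,k}$ parametrize a point of $N_{m+k}$ together with a flag $F_1\subset\dots\subset F_k$ of $(A,B)$-stable subspaces, with $\dim F_i=i$. There are morphisms
$$\rho:N_{m,k}\to N_m\quad\text{and}\quad\pi:N_{m,k}\to N_{m+k}\times\CC^{2k}.$$
The first passes to $V/F_k$. The second, which is projective, forgets the flag but records the eigenvalues on the lines $F_i/F_{i-1}$.

Choosing bases adapted to the flag presents $N_{m,k}$ as the quotient of an open set of block upper triangular triples $(A,B,v)$ by a free action of a parabolic subgroup. In these coordinates $\rho$ is a linear projection. So $\rho$ is smooth, of relative dimension $mk+k+\binom{k+1}2$.

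Put $E_{m,k}=\rho^{-1}(H_m)$. On this smooth scheme $[A,B]$ is a section $s_{m,k}$ of the bundle $\fu_{m,k}$ of endomorphisms that send $V$ into $F_k$ and each $F_i$ into $F_{i-1}$. This bundle has rank $mk+\binom k2$. For $\mathcal E\in D^b(H_m)$ we define
$$\sF_{m,k}(\mathcal E)=R\pi_*\big(K(s_{m,k})\otimes\rho^*\mathcal E\big)\in D^b(N_{m+k}\times\CC^{2k}).$$
The same formula applies to $\mathcal E\in D^b(H_m\times\CC^{2m})$, carrying along the factor $\CC^{2m}$.

\begin{lemma}\label{induction}
For $k\geq1$ we have $\sF_{m,k}(\OO_{X_m})\cong\OO_{X_{m+k}}$ on $N_{m+k}\times\CC^{2k}\times\CC^{2m}$.
\end{lemma}
\begin{proof}
The scheme $E_{m,1}$ has dimension $3m+2$, and the zero scheme of $s_{m,1}$ is $H_{m,m+1}$. Its codimension is $m$, the rank of $\fu_{m,1}$, so $K(s_{m,1})$ resolves $\OO_{H_{m,m+1}}$. The case $k=1$ now follows from parts (a) and (b) of Theorem \ref{haiman}.

For $k\geq2$ it suffices to prove
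\begin{equation}\label{step}
\sF_{m,k}(\OO_{X_m})\cong\sF_{m+1,k-1}(\OO_{X_{m+1}}).
\end{equation}
Write $N=N_{m+1}$ and $N'=N_{m+1,k-1}$, so that $N'$ is smooth over $N$ and
$$E_{m,k}=N'\times_NE_{m,1},\qquad E_{m+1,k-1}=N'\times_NH_{m+1}.$$
Let $Z\to N'$ be the bundle of affine spaces consisting of those $z\in\mathrm{End}(V)$ that send $F_i$ into $F_{i-1}$ for $i\leq k-1$ and induce the same endomorphism of $V/F_{k-1}$ as $[A,B]$. Taking $z=[A,B]$ gives a section $\sigma:N'\to Z$. Over $E_{m+1,k-1}$, the bundle $Z$ is the vector bundle $\fu_{m+1,k-1}$ and $\sigma$ is $s_{m+1,k-1}$.

On the smooth scheme $\widetilde Z=Z\times_{N'}E_{m,k}$, the tautological endomorphism $z$ is a section of the pullback of $\fu_{m,k}$. Its vanishing forces $A$ and $B$ to commute on $V/F_{k-1}$. Its zero scheme is therefore $N'\times_NH_{m,m+1}$, embedded by $z=0$. This has codimension
$$\mathrm{rank}\,\fu_{m+1,k-1}+m=\mathrm{rank}\,\fu_{m,k},$$
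so $K(z)$ resolves its structure sheaf. As $X_m$ is flat over $H_m$, the complex $K(z)\otimes\rho^*\OO_{X_m}$ resolves the structure sheaf of $N'\times_NX_{m,m+1}$.

Let $r:\widetilde Z\times\CC^{2m}\to Z\times\CC^2\times\CC^{2m}$ forget $F_k$ and record the eigenvalues on $F_k/F_{k-1}$. By Theorem \ref{haiman}(b) and flat base change along $N'\to N$,
\begin{equation}\label{on Z}
Rr_*\big(K(z)\otimes\rho^*\OO_{X_m}\big)\cong\OO_{N'\times_NX_{m+1}}.
\end{equation}
Here the right side is the structure sheaf of the zero section of the vector bundle $Z\times_NX_{m+1}$ over $N'\times_NX_{m+1}$. It is resolved on that bundle by the Koszul complex of the tautological section.

Apply $L\sigma^*$ to \eqref{on Z}. Both $\widetilde Z$ and $Z\times_NX_{m+1}$ are pulled back from $N'$ along the smooth map $Z\to N'$, so they are Tor-independent of the section $\sigma$. By base change, the left side becomes the direct image of $K(s_{m,k})\otimes\rho^*\OO_{X_m}$ on $N'\times\CC^{2m+2}$. The right side becomes $K(s_{m+1,k-1})\otimes\rho^*\OO_{X_{m+1}}$. Pushing forward to $N_{m+k}\times\CC^{2(m+k)}$ gives \eqref{step}.
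\end{proof}

\subsection{Adding points to a single ideal}
From now on we put
$$m=\tbinom n2,\qquad J=\fm^{n-1}\in H_m,\qquad I=\fm^n\in H_{m+n},$$
and let $w=(I,0)\in N_{m+n}\times\CC^{2n}$.

\begin{lemma}\label{skyscraper}
The complex $\sF_{m,n}(\OO_J)$ has no cohomology in positive degrees. The fiber of its zeroth cohomology sheaf at $w$ has dimension at most one.
\end{lemma}
\begin{proof}
The complex $\sF_{m,n}(\OO_{X_m})$ is equivariant for the action of $S_m$ on $\CC^{2m}$. Choose a finite equivariant free resolution of $M_J$. Theorem \ref{haiman}(c) and the projection formula then give
$$\sF_{m,n}(\OO_J)\cong\big(\sF_{m,n}(\OO_{X_m})\otimes^L_{R_m}M_J\big)^{S_m},$$
where we push forward along $\CC^{2m}$. By Lemma \ref{induction}, the first factor on the right is a sheaf. This proves the vanishing.

The fiber in question is $(L\otimes_{R_m}M_J)^{S_m}$, where $L$ is the restriction of that sheaf to $\{w\}\times\CC^{2m}$. By Lemma \ref{induction} again, $L$ is a cyclic $R_m$-module, and it is supported at the origin because $I$ is. Hence $L$ has a generator that transforms by a one-dimensional character $\chi$ of $S_m$. It follows that $L\otimes_{R_m}M_J$ is a quotient of $\chi\otimes M_J$. The latter is the regular representation of $S_m$, whose invariants have dimension one.
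\end{proof}

\section{The structure of $\cR$ and the proof of Haiman's conjecture}

\subsection{The complex $\cR$ has one generator}

\begin{theorem}\label{cyclic}
We have $H^t(\cR)=0$ for $t>0$, and $H^0(\cR)$ is generated by $1$ as a module over $\CC[\fg^2\times\CC^{2n}]$.
\end{theorem}
\begin{proof}
We compute $\sF_{m,n}(\OO_J)$ in a second way. Let $(V_J,A_J,B_J,1)$ be the quadruple given by $\CC[x,y]/J$. Let $Q\subseteq N_{m+n}$ be the closed subscheme of left ideals contained in the left ideal of this quadruple. A point of $Q$ has a canonical surjection $V\to V_J$, and $\rho^{-1}(J)$ parametrizes points of $Q$ with a complete stable flag in the kernel. Since $\rho$ is flat, $\sF_{m,n}(\OO_J)$ is the direct image of $K(s_{m,n})|_{\rho^{-1}(J)}$. We may therefore regard it as a complex on $Q\times\CC^{2n}$.

Let $\widetilde Q\to Q$ be the principal bundle of isomorphisms $V\cong\CC^n\oplus V_J$ compatible with the surjection to $V_J$. It is the open subset of the affine space of triples
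$$A=\begin{pmatrix}A_0&a\\0&A_J\end{pmatrix},\qquad B=\begin{pmatrix}B_0&b\\0&B_J\end{pmatrix},\qquad v=\begin{pmatrix}v_0\\1\end{pmatrix}$$
on which $v$ is cyclic. In particular the map $\gamma:\widetilde Q\to\fg^2$ given by $(A_0,B_0)$ is flat.

The pullback of $\rho^{-1}(J)$ to $\widetilde Q$ is $\cG\times_{\fg^2}\widetilde Q$. There $\fu_{m,n}$ becomes $\fn\oplus\mathrm{Hom}(V_J,\CC^n)$, and $s_{m,n}$ becomes $(s,s')$ with
$$s'=A_0b+aB_J-B_0a-bA_J.$$
The entries of $s'$ are functions on $\widetilde Q$. By flat base change and the projection formula, the pullback of $\sF_{m,n}(\OO_J)$ to $\widetilde Q\times\CC^{2n}$ is
\begin{equation}\label{pullback}
\gamma^*\cR\otimes K(s').
\end{equation}

The point $I$ lies in $Q$. Let $\widetilde w\in\widetilde Q\times\CC^{2n}$ be a point over $w$. We have $A_0=B_0=0$ at $\widetilde w$, since $x$ and $y$ annihilate $J/I$. We also have $s'=0$ there, since $A$ and $B$ commute.

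Let $t\geq0$ be the largest integer with $H^t(\cR)\neq0$. This module is graded, so its fiber at the origin is non-zero. The cohomology of \eqref{pullback} in degree $t$ is $\gamma^*H^t(\cR)/(s')$, whose fiber at $\widetilde w$ equals the fiber of $H^t(\cR)$ at the origin. By Lemma \ref{skyscraper}, $t=0$ and this fiber has dimension one. So $H^0(\cR)$ has a single homogeneous generator. Its degree zero part is spanned by $1$, so $1$ is that generator.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Put $d=n^2+n$. The complex $\cR$ lies in degrees $\leq0$, and its support has dimension at most $d$. Hence $\DD\cR$ lies in degrees $\geq-d$. Since $\DD\cR\cong\cR[d]$, the complex $\cR$ is concentrated in degree zero. By Theorem \ref{cyclic} it is the structure sheaf of a closed subscheme $W\subseteq\fg^2\times\CC^{2n}$.

The isomorphism $\DD\OO_W\cong\OO_W[d]$ says that $W$ is Cohen--Macaulay of pure dimension $d$ with trivial dualizing sheaf. In particular $W$ is Gorenstein. Its underlying set is contained in $\IC_n$, and so equals it by Lemma \ref{codim}. Over $U$, Lemma \ref{self dual} identifies $\OO_W$ with the direct image of the structure sheaf of $G/T\times U$. So $W$ is generically reduced and, being Cohen--Macaulay, it is reduced. Thus
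\begin{equation}\label{identification}
\cR\cong\OO_{\IC_n}.
\end{equation}
Normality follows from Lemma \ref{codim} and Serre's criterion. \qed

\section{The commuting scheme}

\subsection{A second Koszul complex}
Let $\widetilde\Lambda=\bigwedge^\bullet\fb^*$ be the Koszul complex of $[A,B]$ on $\cG$, now regarded as a section of $\fb$. Let $\bar q:\cG\to\fg^2$ be the projection. Restricting linear forms from $\fg$ to $\fb$ gives a morphism
$$\eta:\Lambda\to R\bar q_*\widetilde\Lambda,$$
which is an algebra map on homology.

The diagonal entries $\theta_1,\dots,\theta_n$ are global sections of $\fb^*$. They are cycles, and they span the kernel of $\fb^*\to\fn^*$. Filter $\widetilde\Lambda$ by the powers of the ideal they generate. The graded pieces are $K(s)\otimes\bigwedge^i\CC^n[i]$. By \eqref{identification}, the direct image of the $i$th piece lies in the single degree $-i$, so all connecting maps vanish. Therefore
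\begin{equation}\label{homology}
H_\bullet(R\bar q_*\widetilde\Lambda)=\CC[\IC_n]\otimes\textstyle\bigwedge(\theta_1,\dots,\theta_n).
\end{equation}

Let $C_n^\circ\subseteq C_n$ be the dense open set of pairs with distinct joint eigenvalues.

\begin{lemma}\label{sheets}
Over the completion of $\fg^2$ at a point of $C_n^\circ$, the scheme $\cG$ is a disjoint union of $n!$ smooth closed subschemes. The component of $\eta$ belonging to each of them is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Such a pair preserves exactly $n!$ flags. At each of them, the root space argument of Lemma \ref{self dual} shows that
$$0\to\fg/\fb\to(\fg/\fb)^2\to\fg/\fb\to0$$
is exact, where the maps are $a\mapsto([a,A],[a,B])$ and $(a,b)\mapsto[a,B]+[A,b]$. The first map has the same kernel and cokernel as the differential of $\bar q$. So $\bar q$ is an immersion there, of codimension $\dim\fg/\fb$.

Extend the subbundle $\fb\subseteq\fg$ from this sheet to the completion of $\fg^2$. The image of $[A,B]$ in $\fg/\fb$ vanishes on the sheet. It is transverse to zero because the second map is surjective, so it cuts out the sheet. After choosing a complement to $\fb$, the complex $\Lambda$ is the tensor product of the Koszul complex of the $\fb$-component of $[A,B]$ with a resolution of the structure sheaf of the sheet. This proves the lemma.
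\end{proof}

\subsection{Splitting by duality}\label{splitting}

\begin{lemma}\label{injective}
The map $\eta$ is injective on homology.
\end{lemma}
\begin{proof}
We have $\dim\fg^2-\dim\fg=n^2=\dim\cG-\mathrm{rank}\,\fb$. So \eqref{koszul dual} and \eqref{canonical} give
$$\DD\Lambda\cong\Lambda[n^2]\quad\text{and}\quad\DD\widetilde\Lambda\cong\widetilde\Lambda[n^2].$$
The dual of $\eta$ is therefore a morphism $\tau:R\bar q_*\widetilde\Lambda\to\Lambda$. Multiplication by a homogeneous cycle $\zeta$ of $\Lambda$ commutes with $\eta$. It is self-adjoint up to sign for \eqref{koszul dual}, on both $\Lambda$ and $\widetilde\Lambda$. Hence it commutes with $\tau$ up to sign, and on homology
$$\tau\eta(\zeta)=\pm\zeta\cdot\tau(1),\qquad\tau(1)\in H_0(\Lambda)=\CC[C_n].$$
It remains to show that $\tau(1)$ is a unit.

By \eqref{identification} and Lemma \ref{self dual}, the part of $\IC_n$ over $C_n^\circ$ is $G/T\times U$. By Lemma \ref{sheets}, it is finite \'etale of degree $n!$ over the scheme $C_n^\circ$. Duality respects the decomposition into sheets, so $\tau$ restricts to a quasi-isomorphism on each sheet. Over $C_n^\circ$, the map induced by $\tau$ on $H_0$ thus has the form $f\mapsto\mathrm{Tr}(uf)$ for a nowhere vanishing function $u$ on $G/T\times U$.

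Such a function is constant, because $G/T$ is a bundle of affine spaces over the flag variety and the complement of $U$ has codimension two. So $\tau(1)$ equals the non-zero constant $n!\,u$ on the dense open set $C_n^\circ$. It differs from that constant by a nilpotent, and is therefore a unit.
\end{proof}

\subsection{Proof of Theorem \ref{commuting}}
For $\alpha,\beta\in\CC$ and $d\geq0$, the linear form $z\mapsto\mathrm{tr}((\alpha A+\beta B)^dz)$ on $\fg$ is a cycle of $\Lambda$. The map $\eta$ sends this cycle and the function $\mathrm{tr}(\alpha A+\beta B)^d$ to
\begin{equation}\label{power sums}
\sum_i(\alpha x_i+\beta y_i)^d\theta_i\quad\text{and}\quad\sum_i(\alpha x_i+\beta y_i)^d.
\end{equation}
In characteristic zero, the symmetric tensors in the $n$th tensor power of a supercommutative algebra are generated by the power sums. So the elements \eqref{power sums} generate $(R_n\otimes\bigwedge(\theta))^{S_n}$. The ring $\CC[\IC_n]$ is a quotient of $\CC[\fg^2]\otimes R_n$. Averaging over $S_n$ now shows that the image of $\eta$ contains all the $S_n$-invariants of \eqref{homology}.

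By Lemma \ref{injective}, $\CC[C_n]$ is a subring of the domain $\CC[\IC_n]$, and $H_i(\Lambda)$ is a submodule of the torsion-free module $\CC[\IC_n]\otimes\bigwedge^i\CC^n$. It has rank $\binom ni$ by Lemma \ref{sheets}. The invariants form a direct summand of this module of the same rank, and they lie in $H_i(\Lambda)$. Hence the two are equal.

For $i=0$ this says that $\CC[C_n]=\CC[\IC_n]^{S_n}$, which is a normal Cohen--Macaulay domain by Theorem \ref{main}. For $i=1$ it says that $H_1(\Lambda)$ is generated over $\CC[C_n]$ by the elements of the first kind in \eqref{power sums}. Those with $d\leq n-1$ suffice, by the Cayley--Hamilton theorem for $\alpha A+\beta B$. This is the assertion about syzygies. \qed

\subsection{Proof of Corollary \ref{fibers}}
The tangent space to $C_n$ at $(A,B)$ has dimension $n^2$ plus the dimension of the joint centralizer. So the pairs in the first assertion form the smooth locus of $C_n$. A finite surjection from an irreducible Gorenstein variety to a smooth one is flat with Gorenstein fibers, and here its degree is $n!$.

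Let $\mathfrak a\subseteq\CC[\fg^2]$ be the ideal of the origin. The ring $R_n$ embeds in $\CC[\IC_n]$ and maps onto $\CC[\IC_n]/\mathfrak a\CC[\IC_n]$. The ideal $\mathfrak a\CC[\IC_n]$ is spanned by products of elements of $\mathfrak a$ and of $R_n$. Applying the Reynolds operator of $G$ shows that its intersection with $R_n$ is generated by the image of $\mathfrak a^G$. A $G$-invariant function on $\IC_n$ is determined by its values on diagonal pairs. So, by \eqref{power sums}, this image consists of all $S_n$-invariants of $R_n$ without constant term. The fiber over the origin is thus the spectrum of the diagonal coinvariant ring.

Finally, $C_n$ has codimension $n^2-n$ in $\fg^2$, so its canonical module is $H_n(\Lambda)$. By Theorem \ref{commuting} this is the module of alternating elements of $\CC[\IC_n]$. Its minimal number of generators is the multiplicity of $\det$ in the diagonal coinvariant ring. By \cite{Hai3}, that ring has dimension $(n+1)^{n-1}$ and contains $\det$ with multiplicity $\frac1{n+1}\binom{2n}n$. \qed

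\end{document}
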